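\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\A{\mathbf{A}}
\def\B{\mathbf{B}}
\def\va{\mathbf{a}}
\def\vb{\mathbf{b}}
\def\ball{\mathcal{B}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{Anderson Localization for the Magnetic Laplacian\\ with an Alloy-Type Random Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the operator $(D+\beta\A_\omega)^2$ in $\R^d$, $d\ge 2$, whose magnetic field is a periodic field plus a lattice sum of copies of one compactly supported profile, with independent coefficients of bounded density. We prove that a decay estimate on a single scale implies Anderson localization, with no Wegner estimate as input. For zero background field this gives localization near zero energy for every profile, every dimension and every $\beta>0$. For large $\beta$ we obtain localization, up to an exponentially small set of energies, in ranges where the magnetic wells do not percolate.

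\medskip
\noindent{\it MR (2020) Subject Classification}: 82B44; 35Q40; 47B80.
\end{abstract}

\section{Introduction}

Fix $d\ge2$ and set $D=-i\nabla$. Let $\B_0$ and $\vb$ be smooth, real, closed two-forms on $\R^d$, where $\B_0$ is $\Z^d$-periodic and $\vb\not\equiv0$ has compact support. Let $\omega_j$, $j\in\Z^d$, be independent random variables with a common bounded density $\rho$ supported in $[-1,1]$. We study the alloy-type random field
\begin{equation}\label{field}
\B_\omega(x)=\B_0(x)+\sum_{j\in\Z^d}\omega_j\,\vb(x-j)
\end{equation}
and the magnetic Laplacian
\begin{equation}\label{op}
H=(D+\beta\A_\omega)^2,\qquad d\A_\omega=\B_\omega,\quad \beta>0.
\end{equation}
There is no electric potential. The choice $\vb=d\mathbf u$, with $\mathbf u$ compactly supported, gives the random vector potential $\sum_j\omega_j\mathbf u(x-j)$. In the plane $\vb$ is an arbitrary test function and may carry flux.

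The obstacle to proving localization for \eqref{op} has been the Wegner estimate. The derivative of an eigenvalue in $\omega_j$ is an integral of the current, which has no sign and may vanish. Lifshitz tails in the plane were obtained by S.~Nakamura \cite{Nakamura}. For random vector potentials, P.~Hislop and F.~Klopp \cite{HK} proved a Wegner estimate outside the spectrum of the unperturbed operator. Localization is known at certain band edges for weak disorder \cite{GHK} (see also \cite{BTV}), and in the presence of a random electric potential \cite{Ueki}. For lattice models see \cite{KNNN, EH3}.

The work closest to ours is that of L.~Erd\H os and D.~Hasler \cite{EH1, EH2}. They single out \eqref{field} as the natural stationary model and explain why the earlier methods do not reach it. Their theorems concern planar fields that are bounded below by a positive constant and have independent random components on arbitrarily short scales, which serve to detect the current. To our knowledge, localization for \eqref{field} itself has remained open for general $\beta$, and for any $\beta$ when $\vb$ carries flux. We prove it here, without any of these restrictions in the case $\B_0=0$.

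Let $\chi_x$ be the indicator of the unit cube centered at $x\in\Z^d$. We say that $H$ is \emph{localized} in a compact set $I\subset\R$ if, almost surely, its spectrum in $I$ is pure point with exponentially decaying eigenfunctions, and if for some $C,\zeta>0$,
\begin{equation}\label{dyn}
\mathbb E\,\sup_{t\in\R}\big\|\chi_x e^{-itH}1_I(H)\chi_0\big\|\le Ce^{-|x|^\zeta}\qquad\text{for all }x\in\Z^d .
\end{equation}
Our first theorem holds at every field strength.

\begin{thm}\label{thm-1}
Let $\beta>0$ and $0\in\supp\rho$. Assume one of the following.
\begin{enumerate}
\item[(a)] $\B_0=0$. In this case set $E_*=0$.
\item[(b)] $d=2$, $\B_0$ is a positive constant, $\vb\ge0$ and $\supp\rho\subset[0,1]$. In this case set $E_*=\beta\B_0$.
\end{enumerate}
Then $E_*=\min\sigma(H)$ almost surely, and $H$ is localized in $[E_*,E_*+\delta]$ for some $\delta>0$. In case {\rm(a)}, $\sigma(H)=[0,\infty)$ almost surely.
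\end{thm}

The second theorem goes far beyond the spectral edge. Call a $\Z^d$-stationary random set $W\subset\R^d$ \emph{subcritical} if there are $r_0,c_0\in(0,1]$ with the following property. For all large $R$, the probability that some component of the open $r_0$-neighborhood of $W$ meets the unit cube at $0$ and has diameter greater than $R$ is at most $e^{-c_0R}$.

\begin{thm}\label{thm-2}
Assume one of the following.
\begin{enumerate}
\item[(a)] For some integer $\kappa\ge0$ and some $\tau>0$, the set
\begin{equation}\label{well}
\Big\{x:\ \sum_{|\alpha|\le\kappa}|\partial^\alpha\B_\omega(x)|<\tau\Big\}
\end{equation}
is subcritical. Set $J_\beta=[0,c_1\beta^{\frac{2}{\kappa+2}}]$, where $c_1>0$ is small and independent of $\beta$.
\item[(b)] $d=2$, and for some $t\neq0$ the set $\{x:|\B_\omega(x)-t|\ge\delta\}$ is subcritical for every $\delta>0$. Set $\kappa=0$ and $J_\beta=\beta J$, where $J$ is any compact subset of $[0,\infty)\setminus\{|t|,3|t|,5|t|,\dots\}$.
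\end{enumerate}
Then there are $c,\beta_0>0$ such that for $\beta>\beta_0$, $H$ is localized in a deterministic compact set $I_\beta\subset J_\beta$ with
\begin{equation}\label{exc}
|J_\beta\setminus I_\beta|\le\exp\big\{-c\beta^{\frac1{\kappa+2}}\big\}.
\end{equation}
\end{thm}

Hypothesis (a) holds with $\kappa=1$ whenever the translates of $\vb$ have no common zero. Hypothesis (b) holds for a natural class of profiles, with $t$ the median of $\rho$. This confirms, for purely magnetic disorder and up to the set in \eqref{exc}, the localization half of the percolation picture of Landau bands \cite{Trugman}. For random electric potentials such results are due to J.-M.~Combes and P.~Hislop \cite{CH} and W.-M.~Wang \cite{Wang}. We do not know how to remove the exceptional set. Nor do we treat singular distributions, or the spectral edge for an arbitrary pair $(\B_0,\rho)$.

Our starting point is the argument of Z.~Shen \cite{Shen-St} for magnetic Steklov eigenfunctions. There an uncertainty principle \cite{Shen-1996, Shen-2025} turns a field of finite type into an effective potential, and an Agmon estimate gives exponential decay away from the magnetic wells. Section 2 contains local forms of these two steps, which we apply to random wells such as \eqref{well}.

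What is left is the possibility that a well resonates with the given energy. In Section 3 we control this by Cartan's lemma. The idea of using that lemma in place of a Wegner estimate is due to J.~Bourgain \cite{Bourgain}, for analytic potentials on a lattice; see also \cite{ESS}. Here the perturbation is unbounded, a change of one flux alters $\A_\omega$ everywhere, and boundary conditions create edge states. We therefore work with local inequalities that involve no boundary condition, and we absorb complex fluxes by complex gauge transformations. Section 4 gives the resulting criterion for localization, Theorem \ref{criterion}, which applies at any energy. Theorems \ref{thm-1} and \ref{thm-2} are proved in Section 5, and Section 6 contains two examples.

\section{Coercivity and Agmon estimates}

We write $\|u\|_U$ for the norm in $L^2(U)$ and $\ball(x,r)$ for Euclidean balls. On $\Z^d$, $|x|$ is the maximum norm. The open cube with center $x\in\Z^d$ and side $2r+1$ is denoted by $\Lambda(x,r)$, and
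$$
\Lambda_r=\Lambda(0,r),\qquad u_x=\|u\|_{\Lambda(x,0)},\qquad P=D+\beta\A_\omega .
$$
Unless stated otherwise, $u$ is an arbitrary function in $C^\infty(\R^d;\C)$ and $f=(H-E)u$.

Three standard facts will be used. First, a closed two-form $\B$ has the transversal potential $A_l(x)=\sum_k\int_0^1s\,x_kB_{kl}(sx)\,ds$, and two potentials with the same field on a cube are gauge equivalent there. Second, let $H_\Lambda$ be the Dirichlet realization of $H$ in a cube $\Lambda$. The diamagnetic inequality for the heat kernel gives
\begin{equation}\label{weyl}
\operatorname{rank}1_{[0,M]}(H_\Lambda)\le C(d)M^{d/2}|\Lambda| .
\end{equation}
Third, suppose that $\varphi\in C_0^\infty(\R^d;[0,1])$ and $|\nabla^k\varphi|\le Cr^{-k}$ for $k=1,2$. Let $U$ be the $r$-neighborhood of $\supp\nabla\varphi$. The identity $(H-E)(\varphi u)=\varphi f+2D\varphi\cdot Pu-u\Delta\varphi$ and the Caccioppoli inequality give
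\begin{equation}\label{cut}
\|(H-E)(\varphi u)\|\le\|\varphi f\|+C\|f\|_U+Cr^{-1}\big(\sqrt{|E|}+r^{-1}\big)\|u\|_U ,
\end{equation}
with $C$ independent of the field.

The next lemma is a local version of the coercive inequality used in \cite{Shen-St}. The commutator argument is classical; see \cite{HM, Shen-1996}.

\begin{lemma}\label{coercive}
Let $Q$ be a cube of side $h$ and $\B=d\A$. Suppose that $h\sup_Q|\nabla\B|\le C_0\sup_Q|\B|$. Then
\begin{equation}\label{co}
\|(D+\A)u\|_Q\ge c\,h^{-1}\min\big(1,h^2\sup_Q|\B|\big)\,\|u\|_Q ,
\end{equation}
where $c>0$ depends only on $d$ and $C_0$.
\end{lemma}

\begin{proof}
By scaling we may take $h=1$. Write $P=D+\A$ and $\tau=\sup_Q|\B|$. There is a ball $\ball(y,2c)\subset Q$ on which some component $B_{kl}$ has one sign and $|B_{kl}|\ge c\tau$. Let $\varphi\ge0$ be a cut-off function for this ball, equal to $1$ on $\ball(y,c)$. Since $[P_k,P_l]=-iB_{kl}$, an integration by parts gives
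$$
c\tau\|u\|^2_{\ball(y,c)}\le\big|\langle P_lu,P_k(\varphi u)\rangle-\langle P_ku,P_l(\varphi u)\rangle\big|
\le C\|Pu\|_Q\big(\|Pu\|_Q+\|u\|_Q\big).
$$
The inequality $|\nabla|u||\le|Pu|$ and Poincar\'e's inequality give $\|u\|_Q\le C\|Pu\|_Q+C\|u\|_{\ball(y,c)}$. Hence
$$
\min(1,\tau)\|u\|_Q^2\le C\|Pu\|_Q\big(\|Pu\|_Q+\|u\|_Q\big).
$$
This yields \eqref{co} if $\|Pu\|_Q\le\|u\|_Q$. In the opposite case \eqref{co} is trivial.
\end{proof}

We state the Agmon estimate under a hypothesis that also covers spectral gaps.

\begin{lemma}\label{agmon}
There is $M_0=M_0(d)$ with the following property. Let $E\ge0$, $g>0$ and $R\ge r\ge M_0\sqrt{E+g}/g$. Suppose that $\|(H-E)v\|\ge g\|v\|$ for all $v\in C_0^\infty(\ball)$, whenever $\ball\subset\ball(x,R)$ is a ball of radius $r$. Then
\begin{equation}\label{ag}
\|u\|_{\ball(x,r/2)}\le Cg^{-1}\|f\|_{\ball(x,R)}+Ce^{-R/r}\|u\|_{\ball(x,R)} .
\end{equation}
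\end{lemma}

\begin{proof}
Suppose that $\ball(y,r)\subset\ball(x,R)$. Take $v=\varphi u$, where $\varphi=1$ on $\ball(y,r/2)$ and $\supp\varphi\subset\ball(y,3r/4)$. Since $r^{-1}(\sqrt E+r^{-1})\le2g/M_0$, it follows from \eqref{cut} that
$$
\|u\|_{\ball(y,r/2)}\le Cg^{-1}\|f\|_{\ball(x,R)}+CM_0^{-1}\|u\|_{\ball(y,r)} .
$$
The ball $\ball(y,r)$ is covered by $C(d)$ balls of radius $r/2$ with centers in it. So for $M_0$ large, the last term is at most $e^{-1}\sup_{y'\in\ball(y,r)}\|u\|_{\ball(y',r/2)}$. Starting from $y=x$, we iterate $\lfloor R/r\rfloor-1$ times.
\end{proof}

\section{Resonance bounds}

Let $\ell$ be a large integer and $0<m\le1$. A site $x\in\Z^d$ is \emph{$(\ell,m)$-good} for $(\omega,E)$ if
\begin{equation}\label{good}
u_x\le e^{\ell}\max_{|y-x|\le\ell}f_y+e^{-m\ell}\max_{|y-x|\le\ell}u_y\qquad\text{for all }u\in C^\infty(\R^d;\C),
\end{equation}
and \emph{bad} otherwise. By gauge invariance, \eqref{good} is a closed condition on the variables $\omega_j$ with $j$ in
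$$
S_x=\{j\in\Z^d:|j-x|\le2\ell\},
$$
and its probability does not depend on $x$. Since $e^{-m\ell}+e^{-2\ell}\le e^{1-m\ell}$, we also have
\begin{equation}\label{stable}
(\ell,m)\text{-good at }E\ \text{ and }\ |E'-E|\le e^{-3\ell}\quad\Longrightarrow\quad(\ell,m-\ell^{-1})\text{-good at }E'.
\end{equation}

In this section we assume that
\begin{equation}\label{standing}
\ell\ge\ell_*,\qquad\beta\le\ell,\qquad|E|\le2\ell^2,\qquad\tfrac12\ell^{-1/2}\le m\le1 .
\end{equation}
The threshold $\ell_*$ will be increased several times. It depends only on $d$, $\vb$ and $\rho$. For $X\subset\Z^d$ we write $S_X=\bigcup_{x\in X}S_x$.

\begin{lemma}\label{inverse}
Let $x$ be good and $\Lambda=\Lambda(x,\ell)$. There are operators $G_x,K_x:L^2(\Lambda)\to L^2(\Lambda(x,0))$ with $\|G_x\|\le2e^\ell$ and $\|K_x\|\le2e^{-m\ell}$ such that
\begin{equation}\label{inv}
\chi_xu=G_x(H-E)u+K_xu\qquad\text{for all }u .
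\end{equation}
For $g\in L^2(\Lambda(x,0))$, the function $v=G_x^*g$ belongs to $H_0^2(\Lambda)$, and $\|(H_\Lambda-E)v\|\le3\|g\|$.
\end{lemma}

\begin{proof}
By \eqref{good}, the map $(e^\ell f|_\Lambda,e^{-m\ell}u|_\Lambda)\mapsto\chi_xu$ is well defined on a subspace of $L^2(\Lambda)\oplus L^2(\Lambda)$ and has norm at most $\sqrt2$. Extending it to the whole space with the same norm gives \eqref{inv}. Now extend $v$ by zero. By duality, $(H-E)v=g-K_x^*g$ as distributions on $\R^d$. Thus $v$ belongs to $H^2(\R^d)$ and is supported in $\overline\Lambda$.
\end{proof}

The following lemma is the main step. Its constants do not depend on $r$.

\begin{lemma}\label{det}
There is an integer $k_0=k_0(d)\ge1$ with the following property. Let $X$ have fewer than $\ell$ points, let $S=S_X$, and let $r\ge0$ be an integer. Suppose that all sites $|x|\le r$ are good for $(\omega',E)$. Then there is a holomorphic function $F$ on $\{z\in\C^S:|z_j|<12\}$ such that $F(0)=1$, $|F|\le\exp(\ell^{k_0})$, and
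\begin{equation}\label{det-1}
|F(z)|\,\|u\|_{\Lambda_r}\le\exp(\ell^{k_0})\Big\{\|f\|_{\Lambda_{r+\ell}}+\|u\|_{\Lambda_{r+\ell}\setminus\Lambda_r}\Big\}
\end{equation}
for real $z$, where $f=(H-E)u$ and $H$ is the operator for $\omega=\omega'+z$.
\end{lemma}

\begin{proof}
Let $P$, $G_x$ and $K_x$ refer to $\omega'$. Let $\va$ be the transversal potential of $\vb$. Since $\vb$ has compact support, $|\va(y)|\le C(1+|y|)^{-1}$ and $|\nabla\va|\le C$. Set
$$
\va_z=\beta\sum_{j\in S}z_j\,\va(\cdot-j),\qquad H(z)=(P+\va_z)\cdot(P+\va_z).
$$
For real $z$, $H(z)$ is gauge equivalent to the operator for $\omega'+z$. Note that $\#S\le5^d\ell^{d+1}$, so that $|\va_z|+|\nabla\va_z|\le\ell^{d+3}$. For each $|x|\le r$ we shall construct operators, holomorphic in $z$, such that
\begin{equation}\label{det-2}
\chi_xu=G_x(z)(H(z)-E)u+K_x'(z)u+K_x''(z)u .
\end{equation}
They will satisfy $\|G_x(z)\|+\|K_x''(z)\|\le e^{2\ell}$, $\|K_x'(z)\|\le\ell^{-d}$ and $K_x''(0)=0$.

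\medskip
\noindent{\bf Case I.} Suppose that $\dist(x,S)\ge\ell^{d+5}$. On $\Lambda(x,\ell)$ the form $\va_z$ is closed and $|\va_z|\le C\ell^{-3}$. Hence $\va_z=\nabla\phi_z$ there, with $\phi_z$ linear in $z$ and $|\phi_z|\le1$. Thus $H(z)=e^{-i\phi_z}H(0)e^{i\phi_z}$ on this cube. Applying \eqref{inv} to $e^{i\phi_z}u$, we obtain \eqref{det-2} with
$$
G_x(z)=e^{-i\phi_z}G_xe^{i\phi_z},\qquad K_x'(z)=e^{-i\phi_z}K_xe^{i\phi_z},\qquad K_x''(z)=0 .
$$
The bounds hold because $e^{-m\ell}\le e^{-\sqrt\ell/2}$.

\medskip
\noindent{\bf Case II.} Suppose that $\dist(x,S)<\ell^{d+5}$, and let $\Lambda=\Lambda(x,\ell)$. The operator
$$
V(z)=H(z)-H(0)=2\va_z\cdot P+(D\cdot\va_z)+\va_z\cdot\va_z
$$
has formal adjoint $V(\bar z)$ and satisfies
\begin{equation}\label{det-3}
\|V(\bar z)w\|\le\ell^{2d+7}\big(\|Pw\|+\|w\|\big)\qquad\text{for }w\in H_0^1(\Lambda).
\end{equation}
Since $G_x^*$ takes values in $H^2_0(\Lambda)$, we have $G_xV(z)u=(V(\bar z)G_x^*)^*u$. Let $M=\ell^{6d+16}$, and let $\Pi$ be the spectral projection of the Dirichlet realization of $H(0)$ in $\Lambda$ onto $[0,M]$. Then \eqref{det-2} follows from \eqref{inv}, with $G_x(z)=G_x$ and
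$$
K_x'(z)=K_x-\big(V(\bar z)(I-\Pi)G_x^*\big)^*,\qquad K_x''(z)=-\big(V(\bar z)\Pi G_x^*\big)^* .
$$
Both operators are polynomials in $z$, and $K_x''(0)=0$. By Lemma \ref{inverse} and the spectral theorem, $w=(I-\Pi)G_x^*g$ satisfies
$$
\|Pw\|+\|w\|\le3\|g\|\sup_{\lambda>M}\frac{\sqrt\lambda+1}{\lambda-E}\le12M^{-1/2}\|g\| .
$$
With \eqref{det-3} this gives $\|K_x'(z)\|\le\ell^{-d}$. Also, $\|K_x''(z)\|\le2e^\ell\ell^{2d+7}(\sqrt M+1)$. The range of $K_x''(z)$ lies in the fixed space $G_x(\operatorname{Ran}\Pi)$, whose dimension is at most $\ell^{C(d)}$ by \eqref{weyl}.

\medskip
We now sum \eqref{det-2} over $|x|\le r$ and obtain
$$
1_{\Lambda_r}u=G(z)(H(z)-E)u+K'(z)u+K''(z)u,
$$
where the three operators map $L^2(\Lambda_{r+\ell})$ to $L^2(\Lambda_r)$. The ranges of the summands are orthogonal, and the cubes $\Lambda(x,\ell)$ overlap at most $(2\ell+1)^d$ times. Summation therefore costs a factor $(2\ell+1)^{d/2}$ in norm, so that $\|K'\|\le1/2$ and $\|G\|+\|K''\|\le e^{3\ell}$. At most $\ell^{C(d)}$ sites fall under Case II. Hence the range of $K''(z)$ lies in a fixed space of dimension $n\le\ell^{C(d)}$.

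On $L^2(\Lambda_r)$ define
$$
Y(z)=\big(I-K'(z)1_{\Lambda_r}\big)^{-1}K''(z)1_{\Lambda_r},\qquad F(z)=\det\big(I-Y(z)\big).
$$
Then $F$ is holomorphic and $F(0)=1$. Apply Cramer's rule on the span of the ranges of $Y$ and $Y^*$, which has dimension at most $2n$. This shows that $|F|$, and $|F|\,\|(I-Y)^{-1}\|$ when $F\ne0$, are at most $(1+2e^{3\ell})^{2n}$. Finally,
$$
\big(I-K'1_{\Lambda_r}\big)(I-Y)1_{\Lambda_r}u=G(H(z)-E)u+(K'+K'')1_{\Lambda_{r+\ell}\setminus\Lambda_r}u ,
$$
which gives \eqref{det-1}.
\end{proof}

From now on we fix
\begin{equation}\label{gamma}
\gamma=2(k_0+d+3),\qquad p=\gamma d+1,\qquad L=\ell^\gamma .
\end{equation}
The configuration $\omega'$ is supplied by the resampling argument of R.~Moser and G.~Tardos \cite{MT}, in its simplest form.

\begin{lemma}\label{repair}
Suppose that $\PP\{0\text{ is bad}\}\le\ell^{-p}$. Then, with probability at least $1-e^{-\ell}$, there are a set $X\subset\{|x|\le L\}$ of fewer than $\ell$ sites and $\omega'\in[-1,1]^{\Z^d}$ such that $\omega'=\omega$ outside $S_X$ and all sites $|x|\le L$ are good for $\omega'$.
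\end{lemma}

\begin{proof}
Let $\omega^{(0)}=\omega,\omega^{(1)},\dots$ be independent copies of $\omega$. Start from $\omega^{(0)}$. While there is a bad site $|x|\le L$, take the first one in a fixed order, and replace each coordinate $j\in S_x$ by its next unused copy.

Fix a sequence $x_1,\dots,x_\ell$. If these are the first $\ell$ sites chosen, then each $x_i$ is bad for the values $\omega_j^{(n_{ij})}$, $j\in S_{x_i}$, where $n_{ij}=\#\{i'<i:j\in S_{x_{i'}}\}$. Different $i$ involve disjoint sets of variables, so the probability of this is at most $\ell^{-p\ell}$. The procedure thus makes $\ell$ steps with probability at most $((2L+1)^d\ell^{-p})^\ell\le e^{-\ell}$. If it stops earlier, let $X$ be the set of chosen sites and $\omega'$ the final configuration.
\end{proof}

Call an integer $r\ge0$ \emph{nonresonant} if, for all $u$,
\begin{equation}\label{nonres}
\max_{|y|\le r}u_y\le e^{\sqrt L}\Big\{\max_{|y|\le r+\ell}f_y+\max_{r<|y|\le r+\ell}u_y\Big\}.
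\end{equation}

\begin{thm}\label{res-thm}
Assume \eqref{standing} and $\PP\{0\text{ is bad}\}\le\ell^{-p}$. With probability at least $1-2e^{-\ell}$, the following statements hold.
\begin{enumerate}
\item[(i)] The bad sites $|x|\le L$ lie within distance $4\ell$ of a set of fewer than $\ell$ points.
\item[(ii)] Every $r\le L$ is nonresonant.
\end{enumerate}
\end{thm}

\begin{proof}
On the event of Lemma \ref{repair}, every site $|x|\le L$ with $S_x\cap S_X=\emptyset$ is good for $\omega$. This gives (i).

For (ii) we use Cartan's estimate \cite[Chapter I, Theorem 11]{Levin} in the following form. Let $h$ be holomorphic in $|s|\le2e$, with $h(0)=1$ and $|h|\le e^\Theta$. Then for $\theta>0$,
\begin{equation}\label{cartan}
\big|\{s\in[0,1]:\log|h(s)|<-(4+\theta)\Theta\}\big|\le8e^{-\theta}.
\end{equation}

Fix $r\le L$ and $X$, and write $S=S_X$, $N=\#S$. The event that $X$ admits a configuration $\omega'$ as in Lemma \ref{repair} is closed and depends only on the variables outside $S$. Fix these variables in that event, choose $\omega'$, and let $F$ be given by Lemma \ref{det}. The vector $z=(\omega_j-\omega_j')_{j\in S}$ ranges over a cube $\mathcal C\subset[-2,2]^N$ of side $2$ that contains $0$. If $r$ is resonant, then \eqref{det-1} and \eqref{gamma} imply that
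$$
\log|F(z)|\le-\tfrac12\sqrt L<-(4+\theta)\ell^{k_0},\qquad\text{where }\theta=\ell^{d+2}.
$$
Apply \eqref{cartan} to $h(s)=F(sw)$ for each $w\in\partial\mathcal C$; this is allowed because $4e<12$. In the coordinates $z=sw$, Lebesgue measure on $\mathcal C$ is $Ns^{N-1}ds\,d\nu(w)$, where $\nu$ has total mass $2^N$. The conditional probability that $r$ is resonant is therefore at most
$$
8N\big(2\|\rho\|_\infty\big)^Ne^{-\theta}\le\exp\big(-\tfrac12\ell^{d+2}\big).
$$
If $N=0$, then $F=1$ and $r$ is nonresonant. There are at most $\exp(C\ell\log\ell)$ pairs $(r,X)$, so the sum of these probabilities is less than $e^{-\ell}$.
\end{proof}

\section{A criterion for localization}

We now run a multi-scale induction in the manner of \cite{FS, DK}.

\begin{lemma}\label{step}
Under the hypotheses of Theorem \ref{res-thm}, the site $0$ is $(L,m-\ell^{-1})$-good with probability at least $1-2e^{-\ell}$.
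\end{lemma}

\begin{proof}
Assume (i) and (ii) of Theorem \ref{res-thm}. Let $\Phi(r)=\max_{|y|\le r}u_y$ and $\mathcal F=\max_{|y|\le L}f_y$. Suppose that $0\le r_1<s\le L$ are integers and that all sites with $r_1<|y|\le s$ are good. We claim that
\begin{equation}\label{step-1}
\Phi(r_1)\le e^{2\sqrt L}\mathcal F+\min\big(1,e^{4\sqrt L-m(s-r_1)}\big)\Phi(s).
\end{equation}
Since $\Phi$ is nondecreasing, we may assume that $m(s-r_1)>4\sqrt L$. For $|y|\le s$ let
$$
h(y)=2e^\ell\mathcal F+e^{-m(|y|-r_1)}\Phi(r_1)+e^{-m(s-\ell-|y|)}\Phi(s).
$$
Clearly $u_y\le h(y)$ if $|y|\le r_1$ or $|y|\ge s-\ell$. For the remaining $y$ and $|y'-y|\le\ell$, we have $e^\ell\mathcal F+e^{-m\ell}h(y')\le h(y)$. Hence \eqref{good} gives
$$
u_y-h(y)\le e^{-m\ell}\max_{|y'|\le s}\big(u_{y'}-h(y')\big)_+ .
$$
It follows that $u_y\le h(y)$ for all $|y|\le s$. We insert this in \eqref{nonres} with $r=r_1+\lceil2\sqrt L/m\rceil$, noting that $r+2\ell\le s$. The result is
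$$
\Phi(r_1)\le e^{\sqrt L}\Big\{3e^\ell\mathcal F+e^{-2\sqrt L}\Phi(r_1)+e^{2\sqrt L+2\ell+1-m(s-r_1)}\Phi(s)\Big\}.
$$
Absorbing the middle term proves \eqref{step-1}.

By (i), there are at most $\ell$ disjoint intervals $(r_1,s]\subset(0,L]$ of this kind whose total length is at least $L-9\ell^2$. We apply \eqref{step-1} on each of them and use the monotonicity of $\Phi$ in between. This gives
$$
u_0\le\ell e^{2\sqrt L}\mathcal F+\exp\big\{4\ell\sqrt L-m(L-9\ell^2)\big\}\Phi(L)\le e^L\mathcal F+e^{-(m-\ell^{-1})L}\Phi(L),
$$
since $\gamma\ge6$.
\end{proof}

\begin{thm}\label{criterion}
Let $\ell_0\ge\ell_*$, $0<\beta\le\ell_0$ and $0\le E_0\le\ell_0^2$. Suppose that
\begin{equation}\label{initial}
\PP\big\{0\text{ is }(\ell_0,\ell_0^{-1/2})\text{-good at }E_0\big\}\ge1-\ell_0^{-p}.
\end{equation}
Then $H$ is localized in every compact subset of $I=[E_0-e^{-3\ell_0},E_0+e^{-3\ell_0}]$. Here $p$ depends only on $d$, and $\ell_*$ only on $d$, $\vb$ and $\rho$.
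\end{thm}

\begin{proof}
Let $\ell_{n+1}=\ell_n^\gamma$, $m_0=\ell_0^{-1/2}-\ell_0^{-1}$ and $m_{n+1}=m_n-\ell_n^{-1}$. Then $m_n\ge m_*:=\frac12\ell_0^{-1/2}$ for all $n$. Since $2e^{-\ell_n}\le\ell_{n+1}^{-p}$, it follows from \eqref{stable} and Lemma \ref{step}, by induction, that
\begin{equation}\label{fixed}
\PP\{0\text{ is }(\ell_n,m_n)\text{-bad at }E\}\le q_n:=2\exp\big(-\ell_n^{1/\gamma}\big)\qquad\text{for }E\in I,\ n\ge1 .
\end{equation}

We pass to all energies at once by the method of \cite{BK, GK}. Let $n$ be large, $\ell=\ell_n$ and $L=\ell^\gamma$. Choose at most $e^{3\ell}$ points of $I$ such that every point of $I$ is within $e^{-3\ell}$ of one of them. Let $\Omega_n$ be the event that the following statements hold.
\begin{enumerate}
\item[(1)] At none of the chosen energies are there $\ell$ sites $|x|\le L$, at mutual distances greater than $4\ell$, that are all $(\ell,m_n)$-bad.
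\item[(2)] For each eigenvalue $\lambda\le E_0+2$ of $H_{\Lambda_L}$, all sites with $2L\le|x|\le6L^\gamma$ are $(\ell,m_n)$-good at the point of $I$ closest to $\lambda$.
\end{enumerate}
By independence, (1) fails with probability at most $e^{3\ell}((2L+1)^dq_n)^\ell$. The eigenvalues in (2) are independent of the variables attached to the sites in (2). By \eqref{weyl} and \eqref{fixed}, (2) fails with probability at most $CL^{d+\gamma d}q_n$. Thus
\begin{equation}\label{omega}
\PP(\Omega_n^c)\le\exp\big(-\tfrac12\ell^{1/\gamma}\big).
\end{equation}

Suppose that $\omega\in\Omega_n$ and $E\in I$, and let $u$ be a solution of $Hu=Eu$ with $u_y\le(1+|y|)^d$. We claim that
\begin{equation}\label{dich}
u_0\le e^{-\sqrt L}\qquad\text{or}\qquad u_x\le e^{-m_*|x|/4}\ \text{ whenever }4L\le|x|\le4L^\gamma .
\end{equation}
Below, good means $(\ell,m_*)$-good at $E$. If all sites within distance $R$ of $x$ are good, then iteration of \eqref{good} gives
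\begin{equation}\label{iter}
u_x\le e^{-m_*R}\max_{|y-x|\le R+\ell}u_y .
\end{equation}
By (1) and \eqref{stable}, the bad sites $|x|\le L$ lie within distance $4\ell$ of fewer than $\ell$ points. Hence there is an interval of radii in $(0,L]$, of length at least $L/(2\ell)$, that carries only good sites. Let $r$ be an integer in its middle. By \eqref{iter} with $R=L/(5\ell)$, we have $u_y\le e^{-3\sqrt L}$ whenever $||y|-r|\le1$.

Take $\varphi\in C_0^\infty(\Lambda_r)$ with $\varphi=1$ on $\Lambda_{r-1}$. By \eqref{cut}, $\|(H-E)(\varphi u)\|\le e^{-2\sqrt L}$. If $u_0>e^{-\sqrt L}$, it follows that
$$
\dist\big(E,\sigma(H_{\Lambda_L})\big)\le e^{-\sqrt L}\le e^{-3\ell}.
$$
By (2) and \eqref{stable}, all sites with $2L\le|x|\le6L^\gamma$ are then good, and \eqref{iter} with $R=|x|/2$ gives \eqref{dich}.

Almost surely $\Omega_n$ holds for all large $n$, and the same is true with $0$ replaced by any other site. The ranges of $|x|$ in \eqref{dich} cover all large values. So, almost surely, every solution of $Hu=Eu$ with $E\in I$ and $\langle x\rangle^{-d}u\in L^2$ decays exponentially. By the diamagnetic inequality, for every bounded interval $I'$,
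\begin{equation}\label{hs}
\big\|\langle x\rangle^{-d}1_{I'}(H)\big\|_{HS}\le C(I')\big\|\langle x\rangle^{-d}e^{-H}\big\|_{HS}\le C(I') .
\end{equation}
The generalized eigenfunction expansion \cite{KKS} then provides a nonzero solution with $\langle x\rangle^{-d}u\in L^2$ for spectrally almost every $E$. Thus spectrally almost every $E\in I$ is an eigenvalue, and the spectrum in $I$ is pure point.

Finally, let $\{u^k\}$ be an orthonormal basis of eigenfunctions for the range of $1_I(H)$, and let $\alpha_k=\|\langle x\rangle^{-d}u^k\|$. Then $\sum_k\alpha_k^2\le C$ by \eqref{hs}, and $u^k_y\le C\alpha_k(1+|y|)^d$. On $\Omega_n$, for $4L\le|x|\le4L^\gamma$, \eqref{dich} gives
$$
\sum_ku^k_0\,u^k_x\le C|x|^de^{-\sqrt L}.
$$
This sum bounds the norm in \eqref{dyn}, for $I$ and for each Borel subset of $I$. Off $\Omega_n$ that norm is at most $1$. In view of \eqref{omega}, we obtain \eqref{dyn} for any $\zeta<\gamma^{-3}$.
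\end{proof}

\section{Estimates on the initial scale}

It remains to verify \eqref{initial}. We first locate the spectrum. Let $s\in\supp\rho$. Almost surely there are arbitrarily large cubes on which all $\omega_j$ are as close to $s$ as we wish. Transplanting Weyl sequences in the transversal gauge, we see that
\begin{equation}\label{spec}
\sigma(H)\text{ almost surely contains the spectrum for the configuration }\omega\equiv s .
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{thm-1}]
In the plane, $Z=P_1-iP_2$ satisfies
\begin{equation}\label{pauli}
H=Z^*Z+\beta\B_\omega .
\end{equation}
So $H\ge E_*$ in both cases, and the assertions about $\sigma(H)$ follow from \eqref{spec} with $s=0$.

We claim that for large $\ell$, with probability at least $1-\ell^{-p}$,
\begin{equation}\label{gap}
\langle(H-E_*)v,v\rangle\ge c\,\ell^{-1/4}\|v\|^2\qquad\text{for all }v\in C_0^\infty(\Lambda_\ell).
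\end{equation}
Given this, apply Lemma \ref{agmon} with $x=0$, $g=c\ell^{-1/4}$, $r=C\ell^{1/4}$ and $R=\ell$. It gives
$$
u_0\le C\ell^{1/4}\|f\|_{\Lambda_\ell}+Ce^{-c\ell^{3/4}}\|u\|_{\Lambda_\ell}.
$$
Hence \eqref{initial} holds at $E_0=E_*$ for large $\ell_0$, and Theorem \ref{criterion} completes the proof.

To prove \eqref{gap}, let $\tau=\ell^{-1/8}$ and $n=8(p+d+1)$. Tile $\R^d$ by lattice translates $Q$ of a cube of integer side $K$. The number $K$ is large but independent of $\ell$.

\medskip
\noindent{\bf Case (a).} Choose $x_0$ with $\vb(x_0)\neq0$. Conditioning on the other variables shows that $\PP\{|\B_\omega(x_0+j)|\le\tau\}\le C\tau$. These events are independent when $j$ runs over a sufficiently sparse sublattice. Choose $K$ so that each tile contains $n$ such points $x_0+j$. The probability that $\sup_Q|\B_\omega|\le\tau$ for some tile meeting $\Lambda_\ell$ is at most $C\ell^d(C\tau)^n\le\ell^{-p}$.

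Up to translation, the restrictions $\B_\omega|_Q$ lie in one finite-dimensional space. So the hypothesis of Lemma \ref{coercive} holds with a fixed $C_0$. Outside the event above, the lemma gives $\|Pv\|_Q^2\ge c\tau^2\|v\|_Q^2$ on each tile meeting $\Lambda_\ell$. Summation yields \eqref{gap}.

\medskip
\noindent{\bf Case (b).} Choose a disc $\mathcal D$ on which $\vb\ge c>0$, and choose $K$ so that each tile contains $n$ of the discs $\mathcal D+j$. As before, with probability at least $1-\ell^{-p}$ each tile meeting $\Lambda_\ell$ contains such a disc $\mathcal D_Q$ with $\omega_j\ge\tau$. On this disc $\B_\omega-\B_0\ge c\tau$. We claim that, uniformly in $\omega$ and $Q$,
\begin{equation}\label{ucp}
\|v\|_Q^2\le C\big(\|Zv\|_{3Q}^2+\|v\|^2_{\mathcal D_Q}\big)+\tfrac1{18}\|v\|_{3Q}^2 .
\end{equation}
Suppose not. We may fix the tile and the disc, and use the transversal gauge at the center of the tile. There are convergent configurations, with operators $Z_k$, and functions $v_k$ such that
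$$
\|v_k\|_{3Q}=1,\qquad\|v_k\|_Q^2\ge\tfrac1{18},\qquad\|Z_kv_k\|_{3Q}+\|v_k\|_{\mathcal D_Q}\to0 .
$$
By ellipticity a subsequence converges in $L^2(2Q)$. The limit is a nonzero solution of $Zv=0$ that vanishes on $\mathcal D_Q$. This is impossible, since $v$ is an antiholomorphic function times a function without zeros.

Summing \eqref{ucp} over the tiles, we obtain $\|v\|^2\le C\|Zv\|^2+C\sum_Q\|v\|^2_{\mathcal D_Q}$. By \eqref{pauli}, the right-hand side is at most $C\tau^{-1}\langle(H-E_*)v,v\rangle$, which gives \eqref{gap}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-2}]
Let $\mu=\beta^{1/(\kappa+2)}$. Let $W$ be the subcritical set in the hypothesis, with $\delta$ chosen below in case (b). Note that $J_\beta\subset[0,C\mu^2]$. We first find $c_1>0$ such that, for each fixed $C_1$ and all large $\beta$,
\begin{equation}\label{barrier}
\|(H-E)v\|\ge c_1\mu^2\|v\|\qquad\text{for }E\in J_\beta,\ v\in C_0^\infty(\ball),
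\end{equation}
whenever $\ball$ is a ball of radius $C_1/\mu$ disjoint from $W$.

\medskip
\noindent{\bf Case (a).} Tile $\R^d$ by cubes of side $h=1/\mu$. A tile $Q$ that meets $\ball$ contains a point outside $W$. Let $T$ be the Taylor polynomial of $\B_\omega$ of degree $\kappa$ at that point. Then $\sup_Q|T|\ge c\tau h^\kappa$ and $h\sup_Q|\nabla T|\le C\sup_Q|T|$, while $|\B_\omega-T|+h|\nabla(\B_\omega-T)|\le Ch^{\kappa+1}$ on $Q$. For large $\beta$, Lemma \ref{coercive} therefore applies to $\beta\B_\omega$, and $h^2\beta\sup_Q|\B_\omega|\ge c\tau$. We obtain $\|Pv\|^2\ge2c_1\mu^2\|v\|^2$ for some $c_1>0$. This gives \eqref{barrier} for $E\le c_1\mu^2$.

\medskip
\noindent{\bf Case (b).} Choose $\delta<|t|/2$ and $c_1>0$ so that $J$ is at distance at least $2c_1$ from $\{|s|,3|s|,\dots\}$ whenever $|s-t|\le\delta$. Let $H'$ be the Landau Hamiltonian with the constant field $\beta\B_\omega(y)$, where $y$ is the center of $\ball$. Then $\|(H'-E)v\|\ge2c_1\beta\|v\|$. In the transversal gauge at $y$ we have $H'=(P-\va)^2$, where $|\va|\le C$ and $|\nabla\va|\le C\sqrt\beta$ on $\ball$. If \eqref{barrier} failed for $v$, then $\|Pv\|\le C\sqrt\beta\|v\|$, and hence
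$$
\|(H'-E)v\|\le\big(c_1\beta+C\sqrt\beta\big)\|v\| .
$$
This is a contradiction for large $\beta$.

\medskip
By \eqref{barrier}, Lemma \ref{agmon} applies with $g=c_1\mu^2$ and $r=C_1/\mu$ for a suitable $C_1$. Thus there is $c_2>0$ such that
\begin{equation}\label{tunnel}
\|u\|_{\ball(y,r/2)}\le C\|f\|_{\ball(y,r_0/2)}+Ce^{-2c_2\mu}\|u\|_{\ball(y,r_0/2)}
\end{equation}
whenever $\ball(y,r_0/2)$ is disjoint from $W$.

Set $\ell=\lceil\beta\rceil$, $R=\lceil\ell^{1/4}\rceil$ and $\eta=e^{-c_2\mu}$. Define
$$
q(E)=\PP\big\{\dist(E,\sigma(H_{\Lambda_\ell}))<\eta\big\},\qquad I_\beta=\big\{E\in J_\beta:q(E)\le\tfrac12\ell^{-p}\big\}.
$$
The function $q$ is lower semicontinuous, so $I_\beta$ is compact. By \eqref{weyl}, $\int_{J_\beta}q\,dE\le C\eta\ell^{2d}$. Chebyshev's inequality then gives \eqref{exc}.

Fix $E\in I_\beta$, and let $W'$ be the open $r_0$-neighborhood of $W$. With probability at least $1-\ell^{-p}$, we have $\dist(E,\sigma(H_{\Lambda_\ell}))\ge\eta$, and all components of $W'$ that meet $\Lambda_\ell$ have diameter at most $R$. We show that $0$ is $(\ell,\ell^{-1/2})$-good on this event.

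Let $|x|\le\ell-R-3$. Let $U$ be the union of $\Lambda(x,1)$ and the components of $W'$ that meet it. Since these components are open, $\partial U$ is disjoint from $W'$, so that $\dist(\partial U,W)\ge r_0$. Let $\varphi$ be the mollification of $1_U$ at radius $r_0/4$. Then $\varphi=1$ on $\Lambda(x,0)$, and $\varphi$ is supported in $\Lambda(x,R+3)\subset\Lambda_\ell$. By \eqref{cut},
$$
u_x\le\eta^{-1}\|(H-E)(\varphi u)\|\le C\eta^{-1}\Big\{\|f\|_{\Lambda(x,R+3)}+\mu\|u\|_\Gamma\Big\},
$$
where $\Gamma$ is the $(r_0/2)$-neighborhood of $\partial U$. Cover $\Gamma$ by $C(R\mu)^d$ balls $\ball(y,r/2)$ with $y\in\Gamma$, and apply \eqref{tunnel} to each of them. For large $\beta$ this gives
$$
u_x\le e^{\ell/2}\max_{|y-x|\le R+3}f_y+e^{-1}\max_{|y-x|\le R+3}u_y .
$$
Starting from $x=0$, we may iterate $\lfloor\ell/(R+3)\rfloor\ge\sqrt\ell$ times. Hence \eqref{initial} holds at $E$ with $\ell_0=\ell$.

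Since $\ell_*$ does not depend on $\beta$, Theorem \ref{criterion} applies at every $E\in I_\beta$ once $\beta$ is large. Finitely many of the resulting intervals cover $I_\beta$, so $H$ is localized in $I_\beta$.
\end{proof}

\section{Some examples}

\noindent{\bf Profiles without a common zero.}

Suppose that for each $x\in\R^d$ there is $j$ with $\vb(x-j)\neq0$. The background $\B_0$ and the dimension are arbitrary. We show that \eqref{well} is subcritical for $\kappa=1$ and small $\tau$.

Near any point, some component $b_{kl}(\cdot-j)$ has no zero. There the same component of $\B_\omega$ equals $b_{kl}(\cdot-j)(\omega_j+g)$, where $g$ is smooth and does not involve $\omega_j$. At a common zero of $\B_\omega$ and $\nabla\B_\omega$, the number $-\omega_j$ would be a critical value of $g$. By Sard's theorem there is almost surely no such zero. So the probability $q(\tau)$ that \eqref{well} meets a given closed unit cube tends to $0$ with $\tau$.

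These events have a finite range of dependence. A given self-avoiding path of $n$ neighboring cubes thus consists of such cubes with probability at most $q(\tau)^{cn}$. There are at most $C^n$ such paths starting near $0$, and subcriticality follows with $r_0=1/4$.

By Theorem \ref{thm-2}, $H$ is localized for large $\beta$ in all of $[0,c_1\beta^{2/3}]$, except for a set of measure at most $\exp(-c\beta^{1/3})$. If $\B_0=0$ and $0\in\supp\rho$, this whole interval lies in the spectrum.

\medskip
\noindent{\bf Landau bands in the plane.}

Let $d=2$ and $\B_0=0$. Regard $\Z^2$ as the triangular lattice, with edges $\pm e_1$, $\pm e_2$ and $\pm(e_1+e_2)$. Suppose that $\vb\ge0$ and $\sum_j\vb(\cdot-j)=1$, and that two distinct sets $U_j=\{\vb(\cdot-j)>0\}$ meet only if their indices are adjacent. Any smooth periodic partition of unity subordinate to the open stars of the triangulation has these properties. Assume that $\rho$ has a unique median $t$, and that $t\neq0$.

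Let $\delta>0$. For small $r_0$, each component of the $r_0$-neighborhood of $\{|\B_\omega-t|\ge\delta\}$ lies in $\{\B_\omega>t+\delta/2\}$ or in $\{\B_\omega<t-\delta/2\}$. The value $\B_\omega(x)$ is a convex combination of those $\omega_j$ for which $x\in U_j$. A component of the first kind is therefore covered by the sets $U_j$ with $j$ in one cluster of $\{j:\omega_j>t+\delta/2\}$. This is site percolation on the triangular lattice with parameter less than $1/2$, for which the radius of a cluster has an exponential tail \cite{Kesten}. Components of the second kind are treated in the same way. Hence hypothesis (b) of Theorem \ref{thm-2} holds.

For instance, let $\rho$ be uniform on $[\frac12,1]$. By \eqref{spec}, the spectrum contains $[\frac12\beta,\beta]\cup[\frac32\beta,\infty)$. Fix $K>1$ and $\varepsilon>0$, and remove from $[0,K\beta]$ the open intervals of radius $\varepsilon\beta$ around the points $\frac34(2n+1)\beta$, $n\ge0$. For large $\beta$, $H$ is localized in what remains, apart from a set of measure at most $\exp(-c\sqrt\beta)$.

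\end{document}
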